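\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\w}{\mathbf w}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Failure of the three-ball inequality]{Failure of the three-ball inequality in isotropic periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B27, 35B60, 35J10.}
\keywords{Homogenization, Three-ball theorem, Propagation of smallness, Doubling inequality, Periodic potential}

\begin{abstract}
We ask whether the error term in the approximate three-ball inequality of elliptic periodic homogenization can be removed. In every dimension $d>400$ it cannot, even when the coefficient is scalar and $C^\infty$: for a generic such coefficient, no three-ball inequality holds uniformly in the period. Known estimates turn a bound $\delta$ on a small ball into a bound $\exp(-c|\ln\delta|^{3/4})$ on a larger one. We show that $3/4$ cannot be replaced by any exponent larger than $3/4+100/d$. This also disproves a doubling estimate proposed by Kenig, Zhu and Zhuge. The proof combines a long Jordan chain for a periodic Schr\"odinger operator with a random family of wave packets.
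\end{abstract}

\maketitle

\section{Introduction}

A bounded solution of an elliptic equation which is small on one ball is expected to be small on a larger one. The basic quantitative form of this principle is the three-ball inequality
\begin{align}
\|u\|_{r_2}\leq C\|u\|_{r_1}^{\alpha}\|u\|_{r_3}^{1-\alpha},
\label{three}
\end{align}
where $0<r_1<r_2<r_3$, $0<\alpha<1$, and $\|\cdot\|_r$ is the supremum norm on the ball $\B_r$ of radius $r$ about the origin. It holds for equations with Lipschitz coefficients \cite{GL}, and in the plane for bounded measurable ones; see \cite{ARRV}. For $d\geq3$ it can fail when the coefficients are only H\"older continuous \cite{Mi}.

In homogenization the coefficient is $A(x/\epsilon)$ with $A$ periodic, and its Lipschitz constant grows like $1/\epsilon$. Lin and Shen \cite{LS} nevertheless obtained a doubling inequality which is uniform in $\epsilon$, with an implicit constant. Kenig and Zhu \cite{KZ} proved (\ref{three}) up to an additive error which is a power of $\epsilon\ln(\epsilon^{-1}+2)$. Armstrong, Kuusi and Smart \cite{AKS1} reduced the error to $e^{-c/\epsilon}$, and noted that an example of Filonov \cite{F} makes this optimal for H\"older continuous matrices.

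For smooth coefficients one may hope that no error term is needed. Kenig, Zhu and Zhuge \cite{KZZ} studied the constant $C(N)$ in the implication
\begin{align}
\int_{\B_1}u_\epsilon^2\leq N\int_{\B_\varrho}u_\epsilon^2\quad\Longrightarrow\quad\int_{\B_r}u_\epsilon^2\leq C(N)\int_{\B_{\varrho r}}u_\epsilon^2\quad\mbox{for }0<r<1,
\label{doub}
\end{align}
where $\varrho\in(0,1)$ is fixed. They proposed that $C(N)=N^{C(\ln\ln N)^p}$ for Lipschitz coefficients, and pointed out that this would bear on the absolute continuity of the spectrum of periodic operators \cite{Ku}. The behavior of the doubling ratio at the scales which decide this question is singled out in \cite{AKS2} as perhaps the main open problem left by that work.

We consider the most favorable case, that of a smooth isotropic medium. Let $\T^d=(\R/2\pi\Z)^d$, let $a$ be a positive function in $C^\infty(\T^d)$, and let
\begin{align}
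\mathcal L_\epsilon u_\epsilon=-{\rm div}\big(a(\frac x\epsilon)\nabla u_\epsilon\big)=0,\qquad 0<\epsilon\leq1.
\label{main}
\end{align}
This equation reduces to a Schr\"odinger equation with a periodic potential. Thomas's argument \cite{T} therefore excludes eigenvalues, and spectral theory presents no obstacle to (\ref{three}). Combining \cite{AKS1} with the Carleman estimate of Bourgain and Kenig \cite{BK} gives the following bound, which we record for comparison.

\begin{proposition}\label{upper}
Let $d\geq2$ and $0<r_1<r_2<r_3$. If $u_\epsilon$ solves (\ref{main}) in $\B_{r_3}$, $\|u_\epsilon\|_{r_3}\leq1$ and $\|u_\epsilon\|_{r_1}\leq\delta<1$, then
\begin{align}
\|u_\epsilon\|_{r_2}\leq C\exp\big(-c|\ln\delta|^{3/4}\big),
\label{34}
\end{align}
where $C$ and $c>0$ depend only on $a$ and the radii.
\end{proposition}

The inequality (\ref{three}) would replace $3/4$ by $1$. Our main result shows that in high dimensions this is false, and that $3/4$ is asymptotically the right exponent.

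\begin{theorem}\label{th1}
Let $d>400$ and $\theta=\frac34+\frac{100}d$. There is a dense $G_\delta$ subset $\mathcal G$ of the positive functions in $C^\infty(\T^d)$ with the following property. For every $a\in\mathcal G$ and all $0<r_1<r_2<r_3$ there are arbitrarily small $\epsilon$, numbers $\delta\in(0,1)$ with $\epsilon^{-1}\leq|\ln\delta|^\theta$, and real solutions $u_\epsilon$ of (\ref{main}) in $\B_{r_3}$ such that
\begin{align}
\|u_\epsilon\|_{r_3}<1,\qquad\|u_\epsilon\|_{r_1}<\delta,\qquad\|u_\epsilon\|_{r_2}>\exp\big(-|\ln\delta|^\theta\big).
\label{fail}
\end{align}
\end{theorem}

In particular, $a$ may be taken arbitrarily close to a constant. Since $\theta<1$, there are two immediate consequences.

\begin{corollary}\label{cor1}
Let $a\in\mathcal G$ and $0\leq\beta<1/\theta$. There are no radii and no constants $C>0$, $\alpha\in(0,1)$ for which all solutions of (\ref{main}) in $\B_{r_3}$ satisfy
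\begin{align*}
\|u_\epsilon\|_{r_2}\leq\exp(C\epsilon^{-\beta})\,\|u_\epsilon\|_{r_1}^\alpha\|u_\epsilon\|_{r_3}^{1-\alpha}.
\end{align*}
In particular, (\ref{three}) does not hold uniformly in $\epsilon$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $a\in\mathcal G$ and $0<\varrho<1$. If (\ref{doub}) holds for all solutions of (\ref{main}) in $\B_1$, then $C(N)\geq\exp\big(c(\ln N)^{1/\theta}\big)$ for a sequence $N\to\infty$. Hence no bound $C(N)=N^{C(\ln\ln N)^p}$ is possible.
\end{corollary}

Theorem \ref{th1} comes from a construction for periodic potentials. Write $x=(t,y)\in\R\times\R^{d-1}$, and let $\lambda(V)$ be the lowest eigenvalue of $-\Delta+V$ on $\T^d$.

\begin{theorem}\label{th2}
Let $d>400$, let $k\geq0$ be an integer, and let $V_0$ be a real trigonometric polynomial. For large $\tau$ put $E=\tau^{380/d}$ and $T=\tau^{3+76/d}$. There are real trigonometric polynomials $V_\tau$ with $\lambda(V_\tau)=0$ and $V_\tau\to V_0-\lambda(V_0)$ in $C^k$ as $\tau\to\infty$, and real solutions of $\Delta\psi=V_\tau\psi$ in the slab $\{|t|<T\}$, such that
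\begin{align}
|\psi(t,y)|\leq\tau^5\exp\Big(2E|y|-\frac{\tau t^2}{2T}\Big),\qquad\max_{y\in[0,2\pi]^{d-1}}|\psi(0,y)|\geq e^{-CE}.
\label{profile}
\end{align}
\end{theorem}

Across the slab, $\psi$ drops by a factor $\exp(-T^{4/3-O(1/d)})$. The exponent $4/3$ is that of Meshkov's example \cite{Me}, whose potential is complex and not periodic. The closest earlier work is due to Filonov and Krymskii \cite{FK}, who obtained this rate with a real potential in a cylinder. Their potential is periodic in the transversal variables only. Faster decay with variable leading coefficients is constructed in \cite{KLP}, again without periodicity along the axis. In the other direction, Elton \cite{E} excluded superexponential decay in a half-space for classes of periodic potentials in low dimensions. As in \cite{Me} and \cite{FK}, our solution passes through a sequence of plane waves with increasing rates of decay. The new difficulty is that a periodic potential acts on all of these waves at once.

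\begin{remark}
The number $400$ is not optimized, and we prove nothing against (\ref{three}) for $d\leq400$ or for real analytic $a$. Theorem \ref{th2} does not conflict with \cite{T}, because $\psi$ may grow exponentially along the slab.
\end{remark}

The proof has three steps. First we add to $V_0$ a small potential which creates an approximate Jordan chain of large length. Jordan blocks have very accurate approximate eigenvectors (see \cite{TE}), and this gives wave packets which solve the equation, conjugated by a convex weight, up to an arbitrary negative power of $\tau$. Next we superpose about $T$ packets, so that every time-frequency cell modulo $\Z^d$ is occupied. Finally, a resonant error is cancelled by one Fourier mode of the potential, acting on a packet in the same cell. The packets are chosen at random, so that this mode is nonresonant for the other packets. There is one unavoidable exception, caused by the potential being real, and the Jordan chain takes care of it too.

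Section 2 contains notation and elementary estimates. The wave packets are constructed in Section 3, and their frequencies are chosen in Section 4. In Section 5 we prove the theorems, the corollaries and Proposition \ref{upper}. In the proof of Theorem \ref{th2}, constants may depend on $d$, $k$ and $V_0$ but not on $\tau$, and $\tau$ is always assumed to be large.

\section{Preliminaries}

Vectors in $\R^{d-1}$ are regarded as vectors in $\R^d$ with first coordinate zero. The dot product is bilinear on $\mathbb C^d$, and $\zeta^2=\zeta\cdot\zeta$. For a trigonometric polynomial $W$ we put $\|W\|_A=\sum|\widehat W(l)|$, and $\deg W$ is the largest length of a frequency of $W$.

For real $V$ the eigenvalue $\lambda(V)$ is simple. Let $\rho_V>0$ be its eigenfunction, normalized in $L^2(\T^d)$. By standard perturbation theory, $V\mapsto\rho_V$ is continuous on $C^k$ and locally Lipschitz from $L^\infty$ to $L^2$, and
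\begin{align}
\frac d{dr}\lambda(V+rW)=\int_{\T^d}W\rho_{V+rW}^2.
\label{FH}
\end{align}
If $\lambda(V)=0$ and $\Delta\psi=V\psi$, then $u=\psi/\rho_V$ solves ${\rm div}(\rho_V^2\nabla u)=0$. Conversely, $V=\Delta\sqrt a/\sqrt a$ has $\lambda(V)=0$, and $a$ is a constant multiple of $\rho_V^2$.

We use the parameters
\begin{align*}
H=\tau^{19/d},\qquad E=H^{20}\leq\tau^{19/20},\qquad T=H^4\tau^3,\qquad\gamma=H^{-1/3},
\end{align*}
together with the constants
\begin{align}
H_0=20(\|V_0\|_A+1),\qquad L=d(k+20).
\label{const}
\end{align}
Note that $H^{-L}\leq\gamma^{L/4}\leq\tau^{-k-20}$. Define $s=s(t)$ and the weight $\Phi$ by
\begin{align*}
t=H^4\big(E^2s+\tfrac13s^3\big),\qquad\Phi(t)=\int_0^ts(t')\,dt'.
\end{align*}
Then $\tau\leq s(T)\leq2\tau$, and $s$ is odd and concave on $t\geq0$. Hence
\begin{align}
\Phi(t)\geq\frac{\tau t^2}{2T}\qquad\mbox{for }|t|\leq T.
\label{Phi}
\end{align}
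Put $\Lambda=(E^2+s^2)^{1/2}$ and $\ell=H^2\Lambda$, so that $s'=\ell^{-2}$ and $|\ell'|\leq\ell^{-1}$. Fix $\chi\in C_0^\infty(-1,1)$ with $0\leq\chi\leq1$ and $\sum_j\chi(\cdot-j)=1$. Define $t_j$, the cutoffs $\chi_j$ and the \emph{windows} $I_j$ by
\begin{align*}
\int_0^{t_j}\frac{dt}\ell=j,\qquad\chi_j(t)=\chi\Big(\int_0^t\frac{dt'}\ell-j\Big),\qquad I_j=(t_{j-1},t_{j+1}).
\end{align*}
We keep only the windows which meet $(-T,T)$, and write $s_j,\Lambda_j,\ell_j$ for the values at $t_j$. Then
\begin{align}
t_{j+1}-t_j=(1+o(1))\ell_j,\qquad s_{j+1}-s_j=\frac{1+o(1)}{\ell_j},\qquad\sum_j\ell_j\leq CT.
\label{windows}
\end{align}
A smooth function $\varphi$ supported in $I_j$ has \emph{size} $O(\delta)$ if $|\varphi^{(r)}|\leq C_r\delta\ell_j^{-r}$ for all $r\geq0$. We have $\ell\,d/dt=\ell^{-1}d/ds$ and $|d^r\Lambda/ds^r|\leq C_r\Lambda^{1-r}$. It follows that $\chi_j$ has size $O(1)$, and that differentiation and multiplication by $s-s_j$ both reduce the size by a factor $\ell_j^{-1}$.

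In Section 3 we shall fix a vector $\kappa\in\mathbb C^{d-1}$ with $|\Im\kappa|\leq2E$, and a real potential $U=c_*+U^\circ$. Here $c_*$ is a bounded constant, and $U^\circ$ is a trigonometric polynomial of bounded degree with $\|U^\circ\|_A\leq H_0/20$. A \emph{wave} in the window $I_j$ is a function
\begin{align*}
\varphi(t)e^{i\xi\cdot x},\qquad\xi\in\R\times(\Re\kappa+\Z^{d-1}),
\end{align*}
with $\varphi$ smooth and supported in $I_j$. Its size is that of $\varphi$. It is an \emph{atom} if $\varphi=\chi_j$ and $\xi_1\in\lceil\ell_j\rceil^{-1}\Z$. Let $X$ be the Banach space of functions on $\{|t|<T\}$ which are combinations of atoms with summable coefficients. The norm $\|f\|$ is the infimum of the $\ell^1$ norms of the coefficients. Multiplication by $e^{il\cdot x}$, $l\in\Z^d$, permutes the atoms, so
\begin{align*}
\sup|f|\leq\|f\|,\qquad\|Wf\|\leq\|W\|_A\|f\|.
\end{align*}
A wave of size $O(\delta)$ has norm $O(\delta)$. To see this, write $\varphi e^{i\xi_1t}=\sum_{|j'-j|\leq1}\chi_{j'}\varphi e^{i\xi_1t}$. In the term $j'$, expand $\varphi e^{i\xi_1t}$ in a Fourier series on an interval of length $2\pi\lceil\ell_{j'}\rceil$ containing $I_j\cup I_{j'}$. The coefficient at the frequency $\omega$ is $O(\delta(1+\ell_j|\omega-\xi_1|)^{-2})$.

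We work with the conjugated operator and its frozen symbols,
\begin{align*}
P=e^{\Phi+\Im\kappa\cdot y}(-\Delta+U)e^{-\Phi-\Im\kappa\cdot y},\qquad p_j(\xi)=(\xi+i\eta_j)^2+c_*,\qquad\eta_j=(s_j,\Im\kappa).
\end{align*}
For a wave $f=\varphi e^{i\xi\cdot x}$ in $I_j$,
\begin{align}
Pf=\big(p_j(\xi)\varphi+\mathcal D\varphi+U^\circ\varphi\big)e^{i\xi\cdot x},
\label{Pwave}
\end{align}
where $\mathcal D=2(\xi_1+is_j)\mathcal E+\mathcal E^2$ and $\mathcal E=-i\partial_t+i(s-s_j)$. We have $|\xi|^2\leq|p_j(\xi)|+C\Lambda_j^2$. So if $\varphi$ has size $O(\delta)$, then
\begin{align}
\mathcal D\varphi\ \mbox{ has size }\ O\big(\delta H^{-2}(1+|p_j(\xi)|^{1/2})\big).
\label{D}
\end{align}
If $p=p_j(\xi)\neq0$, to \emph{eliminate} $f$ means to replace it by
\begin{align}
f-P(f/p)=-p^{-1}(\mathcal D\varphi+U^\circ\varphi)e^{i\xi\cdot x},
\label{elim}
\end{align}
which is a sum of a bounded number of waves in the same window.

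\begin{lemma}\label{far}
Let $f$ be a wave in $I_j$ of frequency $\xi$ and size $O(1)$.

(a) If $f$ is an atom and $|p_j(\xi)|\geq H_0$, there is $w$ with $\|w\|\leq1$ and $\|Pw-f\|\leq1/10$.

(b) If $|p_j(\xi+e)|\geq H$ for all $e\in\Z^d$ with $|e|\leq L\deg U^\circ$, there is $w$ with $\|w\|\leq C$ and $\|Pw-f\|\leq CH^{-L}$.
\end{lemma}

\begin{proof}
In (a), eliminate $f$ once. By (\ref{D}) and (\ref{elim}) the error is at most $1/20+o(1)$. In (b), perform $L$ rounds of elimination. Each round reduces the sizes by a factor $H^{-1}$.
\end{proof}

We also need two facts about random integer vectors. The second is the classical inner product estimate used by Chor and Goldreich \cite{CG}.

\begin{lemma}\label{count}
(a) Let $q\geq5$, let $Y$ be a positive integer, and let $n$ be uniformly distributed on $\{n\in\Z^q:|n|^2=Y\}$. Then $n$ takes each value with probability at most $CY^{1-q/2}$. If $v\in\Z^q\setminus\{0\}$, then $v\cdot n$ takes each value with probability at most $CY^{-1/6}$. Here $C$ depends only on $q$.

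(b) Let $\mathfrak q$ be a prime. Let $n,n'\in\Z^D$ be independent, with coordinates of modulus less than $\mathfrak q/2$, and suppose that each takes any given value with probability at most $\mathfrak q^{-1-D/2}$. Let $Q=\sum c_rn_rn_r'$, where the $c_r$ are integers not divisible by $\mathfrak q$. Then for any real functions $F,G$ and any $H\geq1$,
\begin{align*}
\mathbb P\big(|Q+F(n)+G(n')|<H\big)\leq CH/\mathfrak q.
\end{align*}
\end{lemma}

\begin{proof}
(a) For $q\geq5$ the sphere contains at least $cY^{q/2-1}$ lattice points \cite{G}. Choose three coordinates, one of them with $v_r\neq0$, and fix the others in at most $CY^{(q-3)/2}$ ways. The remaining points with a given value of $v\cdot n$ lie on a circle. It projects injectively along the $r$-th axis onto an ellipse, or a point, in a square of side $2\sqrt Y$. By Jarn\'ik's theorem \cite{J}, a strictly convex closed curve of length $R\geq1$ contains at most $CR^{2/3}$ lattice points. Thus there are at most $CY^{(q-3)/2+1/3}$ points in all.

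(b) For $m\not\equiv0$ modulo $\mathfrak q$, the matrix $(e^{2\pi imQ/\mathfrak q})$ indexed by $n,n'\in(\Z/\mathfrak q\Z)^D$ has norm $\mathfrak q^{D/2}$. The product of the $\ell^2$ norms of the two distributions is at most $\mathfrak q^{-1-D/2}$. Hence the nontrivial Fourier coefficients of the law of $Q+\lfloor F\rfloor+\lfloor G\rfloor$ modulo $\mathfrak q$ are at most $1/\mathfrak q$, and each residue has probability at most $2/\mathfrak q$.
\end{proof}

\section{Approximate solutions}

In this section we choose $U$ and $\kappa$ and construct the wave packets. We begin with a configuration in $\R^3$. Let
\begin{align*}
h(\nu)=|\nu|^2-1+i\,\nu\cdot(0,0,1),\qquad\nu\in\R^3.
\end{align*}
The zero set of $h$ is a circle $\Gamma$. The \emph{vertices} of the configuration are points
\begin{align*}
\nu_0,\dots,\nu_L\in\Gamma,\qquad\alpha_1,\dots,\alpha_L\in\R^3,\qquad\beta_{n,r}\in\R^3\quad(0\leq n\leq L,\ 0\leq r\leq3).
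\end{align*}
A \emph{word} $\w$ is a formal integer combination of the vertices whose coefficients add up to $1$. Its length is the sum of the moduli of the coefficients, and it determines a point of $\R^3$. For $e\in\R^3$ let
\begin{align*}
D(e)=\Big(\frac1{h(\nu_n+e)}+\frac1{h(\nu_n-e)}\Big)_{0\leq n\leq L}\in\mathbb C^{L+1}.
\end{align*}

\begin{lemma}\label{config}
There are rational vertices and numbers $z_{n,r}\geq0$ such that

(a) $h(\w)\neq0$ for every word of length at most $10L$ other than $\nu_0,\dots,\nu_L$;

(b) $c_n=h(\alpha_n)^{-1}+h(\nu_{n-1}+\nu_n-\alpha_n)^{-1}$ is not real for $1\leq n\leq L$;

(c) $\sum_n\big(D(\alpha_n-\nu_{n-1})+D(\alpha_n-\nu_n)\big)+\sum_{n,r}z_{n,r}D(\beta_{n,r}-\nu_n)=0$.
\end{lemma}

\begin{proof}
The configurations form a connected real analytic manifold, in which the rational ones are dense. If a word contains some $\alpha_n$ or $\beta_{n,r}$, then $\Im h(\w)$ is not identically zero on this manifold. If $\w=\sum m_n\nu_n$ has two nonzero coefficients, then $|\w|^2=\sum m_nm_{n'}\nu_n\cdot\nu_{n'}$ is not constant. So (a) holds on a dense open set.

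By the same argument we can choose $\nu_0,\dots,\nu_L,\nu_*\in\Gamma$ so that $h$ does not vanish on any word of length $3$ in these points which involves at least two of them. The map $h:\R^3\to\mathbb C$ is a submersion at $\nu_*$. For small $\delta>0$ we can therefore choose $\alpha_n$ and $\beta_{n,r}$, tending to $\nu_*$ as $\delta\to0$, with $h(\alpha_n)=i\delta$ and $h(\beta_{n,r})=i^r\delta$. Then $\delta c_n\to-i$, and $\delta D(\beta_{n,r}-\nu_n)$ tends to $i^{-r}$ times the $n$-th basis vector. So for small $\delta$, (b) holds and the origin is interior to the convex hull of the vectors $D(\beta_{n,r}-\nu_n)$. Both conditions are open, and we may move to a rational configuration which also satisfies (a). Every vector of $\mathbb C^{L+1}$ is then a nonnegative combination of the $D(\beta_{n,r}-\nu_n)$, which gives (c).
\end{proof}

Let $M_0=\max\{10L\deg V_0,H_0\}$. Rational matrices are dense in the orthogonal group, by the Cayley transform. Choose a rational orthogonal matrix of order $d-1$ whose last column is not orthogonal to any $m\in\Z^{d-1}$ with $0<|m|\leq M_0$. Multiplying its columns by a suitable integer $M$, we get an orthogonal basis
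\begin{align*}
g_1,\,g_2,\,g_3,\,f_1,\dots,f_{d-4}\in\Z^{d-1}
\end{align*}
of vectors of length $M$. Write $v^g$ and $v^f$ for the orthogonal projections of $v\in\R^d$ on the spans of the $g_r$ and of the $f_r$. By construction,
\begin{align}
m\in\Z^{d-1},\quad m\neq0,\quad m^f=0\qquad\Longrightarrow\qquad|m|>M_0.
\label{long}
\end{align}
Let $\iota:\R^3\to\R^{d-1}$ be the linear map which sends the standard basis to $g_1,g_2,g_3$. We replace $M$ by a large multiple, so that $\iota$ maps all vertices to $\Z^{d-1}$ and $M^2|h(\w)|\geq2H_0$ for all the words in Lemma \ref{config}(a). None of these choices depends on $\tau$.

With $e_\nu=e^{i\iota(\nu)\cdot y}$, define
\begin{align}
V'=2M^2\Re\Big\{\gamma\sum_n(e_{\alpha_n-\nu_{n-1}}+e_{\alpha_n-\nu_n})+\gamma\sum_{n,r}\sqrt{z_{n,r}}\,e_{\beta_{n,r}-\nu_n}+\gamma^2\sum_nc_ne_{\nu_n-\nu_{n-1}}\Big\}.
\label{Vprime}
\end{align}
This potential tends to zero in $C^\infty$. We take
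\begin{align*}
U=V_0+V'-\lambda(V_0+V')=c_*+U^\circ,\qquad U^\circ=V_0^\circ+V',\qquad V_0^\circ=V_0-\widehat V_0(0),
\end{align*}
so that $\lambda(U)=0$, and
\begin{align}
\kappa=\iota(\nu_0)+\frac i2g_3+\frac{\vartheta}{M^2}f_4+\frac iM\big(Ef_1+H^8f_2+H^{-4}f_3\big),\qquad\vartheta=\frac14+H^{-4}.
\label{kappa}
\end{align}

Let $\xi\in\R\times(\Re\kappa+\Z^{d-1})$. We call $(j,\xi)$ \emph{admissible} if
\begin{align*}
\xi^g=\iota(\nu_0),\qquad|p_j(\xi)|\leq H_0,\qquad|(\xi+i\eta_j)\cdot m|\geq H-1\quad\mbox{for }m\in\Z^d,\ 0<|m|\leq M_0.
\end{align*}
For an admissible pair and a word $\w$ of length at most $10L$, direct calculation gives
\begin{align}
p_j\big(\xi+\iota(\w-\nu_0)\big)&=p_j(\xi)+M^2h(\w),\label{symb1}\\
\big|p_j\big(\xi+m+\iota(\w-\nu_0)\big)\big|&\geq H\qquad\mbox{if }0<|m|\leq M_0.\label{symb2}
\end{align}
Put $\xi^n=\xi+\iota(\nu_n-\nu_0)$. In the next two lemmas, a term $O(\delta)$ stands for a sum of a bounded number of waves in $I_j$ of size $O(\delta)$, with frequencies $\xi+e$, $e\in\Z^d$, $|e|\leq C$. The first lemma says that, to leading order, $P$ acts on the frequencies $\xi^0,\dots,\xi^L$ as a Jordan block.

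\begin{lemma}\label{dress}
Let $(j,\xi)$ be admissible, $p=p_j(\xi)$ and $0\leq n\leq L$. There is a linear operation $S_n$ such that, for $\varphi$ of size $O(1)$, we have $S_n\varphi=\varphi e^{i\xi^n\cdot x}+O(\gamma)$ and
\begin{align*}
PS_n\varphi=p\varphi e^{i\xi^n\cdot x}+\gamma^2\mu_n\varphi e^{i\xi^{n-1}\cdot x}+\sum_{n'=0}^L\varphi_{n'}e^{i\xi^{n'}\cdot x}+O(\gamma^{L+2}).
\end{align*}
Here $\mu_n=M^2(\bar c_n-c_n)\neq0$ for $n\geq1$, the second term is absent for $n=0$, and $\varphi_{n'}$ has size $O\big(\min\{\gamma^3+\gamma^2|p|,\ \gamma^{2|n-n'|}\}\big)$.
\end{lemma}

\begin{proof}
We give each wave a label $(m,\w)$, its frequency being $\xi+m+\iota(\w-\nu_0)$. The initial wave $\varphi e^{i\xi^n\cdot x}$ has the label $(0,\nu_n)$. A Fourier mode of $V_0^\circ$ changes $m$. An exponential in (\ref{Vprime}), or its conjugate, adds the corresponding formal difference of vertices to $\w$. The operator $\mathcal D$ preserves the label.

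Apply (\ref{Pwave}) to the initial wave. Keep the waves with labels $(0,\nu_{n'})$ and eliminate the others. Treat the waves so produced in the same way, for $2L+4$ rounds. Let $S_n\varphi$ be the initial wave minus all the quotients which occur in (\ref{elim}). All labels have $|m|\leq M_0$ and words of length at most $10L$. So the divisors have modulus at least $H_0$ by (\ref{symb1}), and at least $H=\gamma^{-3}$ when $m\neq0$ by (\ref{symb2}).

An elimination with $m\neq0$ gains a factor $\gamma^3$. An elimination with $m=0$ gains a factor $\gamma$, except in the terms coming from $V_0^\circ$, and these have $m\neq0$. Thus two consecutive rounds gain $\gamma$, and the waves left at the end are $O(\gamma^{L+2})$. An eliminated wave with $m=0$ contains a factor from $V'$. Hence all the quotients are $O(\gamma)$.

It remains to examine the waves that are kept. Assign the height $n$ to $\nu_n$ and $\beta_{n,r}$, the height $n-\frac12$ to $\alpha_n$, and extend linearly to words. An exponential in (\ref{Vprime}) with the factor $\gamma$ changes the height by at most $\frac12$, and one with the factor $\gamma^2$ changes it by $1$. So every contribution to $(0,\nu_{n'})$ has size $O(\gamma^{2|n-n'|})$. It has size $O(\gamma^3)$ if it involves $\mathcal D$ or $V_0^\circ$, or has order at least three in $\gamma$.

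Apart from $p\varphi e^{i\xi^n\cdot x}$, the other contributions come from one exponential with the factor $\gamma^2$, or from two with the factor $\gamma$. In the second case both must involve the same vertex $\alpha$ or $\beta$, and the divisor $p+M^2h(\w)$ may be replaced by $M^2h(\w)$ at a cost $O(\gamma^2|p|)$. The pairs of opposite exponentials return to $\nu_n$, and their sum vanishes by Lemma \ref{config}(c). The remaining pairs join $\nu_{n'-1}$ and $\nu_{n'}$, in either direction, through the two words in the definition of $c_{n'}$. They contribute $-M^2\gamma^2c_{n'}$. The single exponential contributes $M^2\gamma^2c_{n'}$ from $\nu_{n'-1}$ to $\nu_{n'}$, and $M^2\gamma^2\bar c_{n'}$ from $\nu_{n'}$ to $\nu_{n'-1}$. Only the term $\gamma^2\mu_n$ survives.
\end{proof}

\begin{lemma}\label{packet}
Let $(j,\xi)$ be admissible and $p=p_j(\xi)$.

(a) If $|p|\leq\gamma^3$, there is $u=\chi_je^{i\xi\cdot x}+O(\gamma^{1/2})$ with $\|Pu\|\leq C\gamma^{L/4}$.

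(b) There is $w$ with $\|w\|\leq C\gamma^{-5/2}$ and $\|Pw-\chi_je^{i\xi\cdot x}\|\leq C\gamma^{1/2}$.
\end{lemma}

\begin{proof}
(a) Say that an error $\sum_n\varphi_ne^{i\xi^n\cdot x}$ has order $\delta$ if each $\varphi_n$ has size $O(\delta\gamma^{n/4})$. We start from $S_0\chi_j$. By Lemma \ref{dress} its error has order $\gamma^{5/2}$, up to $O(\gamma^{L+2})$.

Given an error of order $\delta$, set aside the term $n=L$, and subtract
\begin{align*}
\sum_{n<L}(\gamma^2\mu_{n+1})^{-1}S_{n+1}\varphi_n=O(\delta\gamma^{-2})
\end{align*}
from the approximate solution. This cancels the terms $n<L$. The term $n$ creates at $\xi^{n'}$ a new error of size $O(\delta\gamma^{n/4}\gamma^{\max\{1,\,2|n'-n-1|-2\}})$. For every integer $r$ we have $\max\{1,2|r-1|-2\}\geq\frac r4+\frac12$. So the new error has order $\delta\gamma^{1/2}$, up to $O(\delta\gamma^L)$. After $L$ such steps, the last error and all the terms set aside are $O(\gamma^{L/4})$. The corrections add up to $O(\gamma^{1/2})$.

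(b) Take $w=p^{-1}S_0\chi_j$ if $|p|\geq\gamma^{5/2}$, and $w=(\gamma^2\mu_1)^{-1}S_1\chi_j$ otherwise.
\end{proof}

We fix a constant $R_0\geq2L\deg U^\circ$ such that all the frequencies of the function $u$ in Lemma \ref{packet}(a) lie within $R_0/2$ of $\xi$.

\section{Choice of the frequencies}

A \emph{cell} consists of a window $I_j$ and a class in $\lceil\ell_j\rceil^{-1}\Z/\Z$. An atom belongs to the cell given by its window and the class of $\xi_1$. Two atoms in the same cell differ by a factor $e^{il\cdot x}$ with $l\in\Z^d$. By (\ref{windows}) there are at most $CT$ cells. In a given cell we choose a random frequency
\begin{align*}
\xi=\Big(\omega,\ \Re\kappa+\sum_{r=1}^{d-4}n_rf_r\Big),\qquad n_r\in\Z.
\end{align*}
By (\ref{kappa}), with a bounded real constant $c_{**}$,
\begin{align*}
\tfrac12\Im p_j(\xi)&=s_j\omega+MEn_1+MH^8n_2+MH^{-4}n_3,\\
\Re p_j(\xi)&=M^2\sum_rn_r^2+\big(\omega^2+2\vartheta n_4-|\eta_j|^2+c_{**}\big).
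\end{align*}
The coordinates are chosen in the following order, each uniformly among the values allowed.

(1) The number $\omega$ lies in the class of the cell and in $[E/4,\,E/4+E/H]$.

(2) For $r=1,2,3$, the partial sum of $\frac12\Im p_j(\xi)$ ending with the term in $n_r$ has modulus at most $H^2$ times the coefficient of $n_r$. There are at least $H^2$ choices each time. We get $M|n_1|\leq|s_j|\omega/E+MH^2$, $|n_2|+|n_3|\leq CH^{14}$ and $|\Im p_j(\xi)|\leq2MH^{-2}$.

(3) We take $n_4=2M^2n$ with $1\leq n\leq H^4$, such that the bracket in $\Re p_j(\xi)$ is within $M^2H^{-2}$ of $M^2\Z$. Since $2\vartheta n_4=M^2(n+4nH^{-4})$, there are at least $H^2$ choices.

(4) The vector $(n_5,\dots,n_{d-4})$ lies on the sphere $\sum_{r\geq5}n_r^2=Y$, where $Y$ is the integer for which $|\Re p_j(\xi)|\leq M^2H^{-2}$. As $|\eta_j|^2=(1+o(1))\Lambda_j^2$, the bounds above give $\frac12\Lambda_j^2\leq M^2Y\leq2\Lambda_j^2$.

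Thus $|p_j(\xi)|\leq CH^{-2}$. By Lemma \ref{count}(a) with $q=d-8$, conditionally on steps (1)--(3),
\begin{align}
(n_5,\dots,n_{d-4})\mbox{ takes each value with probability at most }C\Lambda_j^{10-d}.
\label{entropy}
\end{align}

Call $v\in\R^d$ \emph{nondegenerate} if $v\cdot f_r\in\Z$ for $r\geq5$, the list $v_1,\,v\cdot f_1,\dots,v\cdot f_{d-4}$ is not zero, and its last nonzero entry has modulus at least $1/5$. For such $v$ and any interval $I$ of length at most $CH$,
\begin{align}
\mathbb P(v\cdot\xi\in I)\leq CH^{-1}.
\label{anti}
\end{align}
Indeed, if $v\cdot f_r\neq0$ for some $r\geq5$, we condition on steps (1)--(3) and use Lemma \ref{count}(a), noting that $Y^{-1/6}\leq H^{-2}$. Otherwise we condition on the coordinates before the last nonzero entry. The corresponding coordinate has at least $H^2$ equally likely values, at mutual distance at least $1$, and the later coordinates do not affect $v\cdot\xi$.

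By (\ref{long}), every $m\in\Z^d$ with $0<|m|\leq M_0$ is nondegenerate. So with probability $1-o(1)$ we have $|\xi\cdot m|\geq H$ for all these $m$. We condition the law of $\xi$ on this event, which at most doubles any probability. Then $(j,\xi)$ is admissible, with $|p_j(\xi)|\leq\gamma^3$.

Fix integers $N_0,N_1$, depending only on $d$, with
\begin{align}
H^{-N_0}\leq\tau^{-d-6},\qquad\tau^{8N_0}H^{-(N_1-2N_0)/2}\leq\tau^{-d-6}.
\label{N01}
\end{align}
In each cell take $N_1$ samples of $\xi$, all the samples being independent. We call them \emph{packets}, and write $j_b$ and $\xi_b$ for the window and the frequency of the packet $b$. There are at most $CN_1T\leq\tau^4$ packets. An atom $\chi_je^{i\xi\cdot x}$ is \emph{resonant} if $|p_j(\xi)|<H_0$. In that case $|\xi|\leq C\tau$, so there are at most $\tau^{d+4}$ resonant atoms.

\begin{lemma}\label{private}
The packets can be chosen with the following two properties.

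(a) $|\xi_b^f-\xi_{b'}^f|>2R_0$ whenever $b\neq b'$.

(b) For each resonant atom $\chi_je^{i\xi\cdot x}$ there is a packet $b$ in its cell such that $l=\xi-\xi_b$ satisfies $|l_1|\geq EH^{-2}$ and
\begin{align}
|p_{j_{b'}}(\xi_{b'}+\sigma l+e)|\geq H
\label{nonres}
\end{align}
for all packets $b'$, all $\sigma=\pm1$ and all $e\in\Z^d$ with $|e|\leq R_0$, except possibly when

\quad(i) $b'=b$ and $\sigma=1$, or

\quad(ii) $b'\neq b$, $\sigma=-1$, and $v=\xi_{b'}+e-\xi$ has $v^f=0$ and $|v_1|<1/5$.
\end{lemma}

\begin{proof}
By (\ref{entropy}), (a) fails with probability at most $C\tau^8E^{10-d}=o(1)$. For (b) we fix a resonant atom, and show that it has no suitable packet with probability at most $2\tau^{-d-6}$. A union bound then finishes the proof.

Let $b$ be a packet in the cell of the atom. Call $b$ \emph{defective} if $|l_1|<EH^{-2}$, or if (\ref{nonres}) fails for $b'=b$, $\sigma=-1$ and some $e$. Say that $b$ \emph{collides} with $b'\neq b$ if $|l_1|\geq EH^{-2}$ and (\ref{nonres}) fails for some $\sigma,e$ not covered by (ii). We need a packet which is not defective and collides with no other.

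\medskip\noindent\textbf{Step 1}: One packet. We claim that
\begin{align}
\mathbb P(b\mbox{ is defective})\leq CH^{-1},\qquad\mathbb P(b\mbox{ collides with }b'\mid\xi_{b'})\leq CH^{-1}.
\label{one}
\end{align}
The event $|l_1|<EH^{-2}$ has probability $O(H^{-1})$ by step (1) of the construction. Next, $|\xi_b|^2=|\eta_j|^2-c_*+o(1)$. So the failure of (\ref{nonres}) for given $\sigma,e$ places $v\cdot\xi_b$ in an interval of length $O(H)$ which does not depend on $\xi_b$, where
\begin{align*}
v=\xi-e\quad\mbox{if }b'=b,\ \sigma=-1;\qquad v=\xi_{b'}+e+\sigma\xi\quad\mbox{if }b'\neq b.
\end{align*}
In all cases $v\cdot f_r\in\Z$ for $r\neq4$. In the first case $v\cdot f_4\in\vartheta+\Z$. In the second, $v\cdot f_4\in2\vartheta+\Z$ if $\sigma=1$, and $v\cdot f_4\in\Z$ if $\sigma=-1$. Thus $v$ is nondegenerate outside the exception (ii), and (\ref{one}) follows from (\ref{anti}).

\medskip\noindent\textbf{Step 2}: Pairs of packets. We claim that
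\begin{align}
\sum_{b'\neq b}\mathbb P(b\mbox{ collides with }b')\leq CH^{-11}.
\label{pair}
\end{align}
At the cost of a factor $4$ we may use the laws given by steps (1)--(4), without the later conditioning. Fix $\sigma,e$, and condition on the first coordinate of $\xi_b$. This fixes $l_1$, and we may assume $|l_1|\geq EH^{-2}$. Since $p_j(\xi)$ and $p_j(\xi_b)$ are bounded, $\eta_j\cdot l=O(1)$. If (\ref{nonres}) fails, its imaginary part gives, with $j'=j_{b'}$,
\begin{align*}
\big|(s_{j'}-s_j)(\sigma l_1+e_1)+\eta_j\cdot e\big|\leq H,
\end{align*}
where $e_1$ is the first coordinate of $e$. This confines $s_{j'}$ to an interval of length at most $4H^3/E$, within distance $C\Lambda_jH^2/E$ of $s_j$. In particular $\Lambda_{j'}=(1+o(1))\Lambda_j$. By (\ref{windows}), the number of packets $b'$ in these windows is at most
\begin{align*}
C\ell_j^2H^3/E=C\Lambda_j^2H^{-13}.
\end{align*}

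For such a packet $b'$, let $n,n'\in\Z^{d-3}$ be the vectors $(\lfloor\omega\rfloor,n_1,\dots,n_{d-4})$ of $b$ and $b'$, with coordinates numbered from $0$. The real part of the symbol in (\ref{nonres}) has the form
\begin{align*}
-2\sigma\Big(n_0n_0'+M^2\sum_{r\geq1}n_rn_r'\Big)+F(n)+G(n').
\end{align*}
Choose a prime $\mathfrak q\in[\Lambda_j^2/H,\,2\Lambda_j^2/H]$. The coordinates of $n,n'$ are $O(\Lambda_j)=o(\mathfrak q)$, and
\begin{align*}
\Lambda_j^{10-d}\,\mathfrak q^{1+(d-3)/2}\leq C\Lambda_j^9H^{-(d-1)/2}\leq C\tau^{9-19(d-1)/(2d)}=o(1).
\end{align*}
By (\ref{entropy}) and Lemma \ref{count}(b), the real part has modulus less than $H$ with probability at most $CH^2\Lambda_j^{-2}$. This proves (\ref{pair}).

\medskip\noindent\textbf{Step 3}: Conclusion. Join $b$ and $b'$ by an edge when $b$ lies in the cell of the atom and collides with $b'$. Disjoint edges are independent. By (\ref{pair}), the probability that there are $N_0$ disjoint edges is at most $(CN_1H^{-11})^{N_0}\leq H^{-N_0}$.

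If there are not, the endpoints of a maximal family of disjoint edges form a set $Z$ of fewer than $2N_0$ packets which meets every edge. If (b) fails, every packet of the cell outside $Z$ is then defective or collides with a member of $Z$. Fix $Z$, for which there are at most $\tau^{8N_0}$ possibilities, and condition on the frequencies of its members. The events in question become independent, and by (\ref{one}) each has probability at most $H^{-1/2}$. There are at least $N_1-2N_0$ of them. The claim now follows from (\ref{N01}).
\end{proof}

We fix packets as in Lemma \ref{private}. Let $u_b$ be the function given by Lemma \ref{packet}(a) for the packet $b$, and let $u_0=\sum_bu_b$. Then
\begin{align}
\|u_0\|\leq C\tau^4,\qquad\|Pu_0\|\leq C\tau^{-k-16}.
\label{u0}
\end{align}

\section{Failure of the three-ball inequality}

We now correct $u_0$ to an exact solution by a small change of the potential. Let $\mathcal W$ be the space of real trigonometric polynomials whose frequencies satisfy $H\leq|l|\leq C_0\tau$. Here $C_0$ is large enough to include all the vectors $l$ of Lemma \ref{private}.

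\begin{lemma}\label{linear}
For every $f\in X$ there are $W\in\mathcal W$ and $w\in X$ with $Pw\in X$ and
\begin{align*}
\|W\|_A\leq C\|f\|,\qquad\|w\|\leq C\tau^4\|f\|,\qquad\|Pw+Wu_0-f\|\leq\tfrac12\|f\|.
\end{align*}
\end{lemma}

\begin{proof}
Write $f$ as a combination of atoms whose coefficients have $\ell^1$ norm at most $2\|f\|$. It suffices to treat $f=c\chi_je^{i\xi\cdot x}$ with $|c|=1$, with an error at most $1/4$. Put $\zeta=\xi+i\eta_j$, and $\zeta_b=\xi_b+i\eta_{j_b}$ for each packet $b$.

\medskip\noindent\textbf{Case 1}: The atom is not resonant. We take $W=0$ and use Lemma \ref{far}(a).

\medskip\noindent\textbf{Case 2}: The atom is resonant, and some packet $b'$ has $\xi_{b'}-\xi=(v_1,0)$ with $|v_1|<1/5$. Then $\zeta_{b'}$ and $\zeta$ differ only in their first coordinates. The squares of these coordinates differ by at most $H_0+1$, and their sum has real part at least $E/2-1$. Hence $|\zeta_{b'}-\zeta|=o(1)$, and $(j,\xi)$ is admissible. We take $W=0$ and use Lemma \ref{packet}(b).

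\medskip\noindent\textbf{Case 3}: The atom is resonant and Case 2 does not apply. Take $b$ and $l$ from Lemma \ref{private}(b), and let
\begin{align*}
W=ce^{il\cdot x}+\bar ce^{-il\cdot x}.
\end{align*}
Then $Wu_0$ is a sum of unimodular multiples of the functions $e^{i\sigma l\cdot x}u_{b'}$. The term with $b'=b$, $\sigma=1$ equals $f$, up to an error of norm $O(\gamma^{1/2})$.

By Lemma \ref{private}(a), at most one packet $b'\neq b$ has $|\xi_{b'}^f-\xi^f|\leq R_0$. Leave aside its term with $\sigma=-1$. For all the other terms, (\ref{nonres}) holds for every $|e|\leq R_0$. So Lemma \ref{far}(b) applies to each of their waves. These terms are cancelled by $Pw$ with $\|w\|\leq C\tau^4$, up to an error $C\tau^4H^{-L}=o(1)$.

The term left aside is a unimodular multiple of the atom of frequency $\xi_{b'}-l$ in the window $j'=j_{b'}$, up to an error $O(\gamma^{1/2})$. By Lemma \ref{far}(a), the proof is complete once we show that
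\begin{align}
|p_{j'}(\xi_{b'}-l)|\geq H_0.
\label{twin}
\end{align}
Let $v=\xi_{b'}-\xi$. If $v^f\neq0$ or $|v_1|\geq1/5$, then (\ref{twin}) follows from (\ref{nonres}) with $e=0$. Otherwise $v^g$ is an integer vector, and it is nonzero because Case 2 does not apply. So $|v^g|>M_0$ by (\ref{long}). We have
\begin{align*}
\zeta_{b'}-\zeta=(z,v^g),\qquad z=v_1+i(s_{j'}-s_j).
\end{align*}
The components of $\zeta_b$ and $\zeta_{b'}$ along the $g_r$ are both equal to the bounded vector $\kappa'=\iota(\nu_0)+\frac i2g_3$. Let $\omega,\omega'$ be the first coordinates of $\xi_b,\xi_{b'}$. Expanding $(\zeta_b+(z,v^g))^2$ and $(\zeta_{b'}-(z,v^g))^2$ gives
\begin{align*}
p_{j'}(\xi_{b'}-l)&=z\big(2\omega+v_1+i(s_j+s_{j'})\big)+2\kappa'\cdot v^g+|v^g|^2+o(1),\\
p_j(\xi)&=-z\big(2\omega'-v_1+i(s_j+s_{j'})\big)-2\kappa'\cdot v^g+|v^g|^2+o(1).
\end{align*}
Since $\omega,\omega'\in[E/4,\,E/4+E/H]$, the two factors multiplying $z$ have ratio $1+O(H^{-1})$. Eliminating $z$, we obtain
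\begin{align*}
p_{j'}(\xi_{b'}-l)=(2+o(1))|v^g|^2-(1+o(1))p_j(\xi).
\end{align*}
As $|v^g|^2>H_0^2$ and $|p_j(\xi)|<H_0$, this proves (\ref{twin}).
\end{proof}

With this lemma we can finish the construction.

\begin{proof}[Proof of Theorem \ref{th2}]
Write $\lambda_W=\lambda(U+W)$, so that $\lambda_0=0$ and $|\lambda_W|\leq\|W\|_A$. The potentials $U$ converge in $C^\infty$ as $\tau\to\infty$. Hence the functions $\rho_U^2$ are uniformly smooth, and their Fourier coefficients at $|l|\geq H$ are $O(\tau^{-5})$. By (\ref{FH}), for small $W,W'\in\mathcal W$,
\begin{align}
|\lambda_{W+W'}-\lambda_W|\leq C\big(\tau^{-5}+\|W\|_A+\|W'\|_A\big)\|W'\|_A.
\label{lam}
\end{align}
We look for a zero of
\begin{align*}
F(W,w)=(P+W-\lambda_W)(u_0+w)
\end{align*}
by iteration, starting from $(0,0)$. By (\ref{u0}), $\delta_0=\|F(0,0)\|\leq C\tau^{-k-16}$. Given $(W,w)$, let $(W',w')$ be provided by Lemma \ref{linear} for $f=-F(W,w)$. Then
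\begin{align*}
F(W+W',w+w')={}&\big(F(W,w)+Pw'+W'u_0\big)+W'w\\
&+(W+W'-\lambda_{W+W'})w'-(\lambda_{W+W'}-\lambda_W)(u_0+w).
\end{align*}
Suppose that the norms of the errors have decreased by a factor $3/4$ at every earlier step. Summing the increments gives
\begin{align}
\|W\|_A\leq C\delta_0,\qquad\|w\|\leq C\tau^4\delta_0,
\label{small}
\end{align}
with $C$ independent of the step. The first bracket above has norm at most $\frac12\|F(W,w)\|$. By (\ref{u0}), (\ref{lam}) and (\ref{small}), the other terms have norm at most $C\tau^{-1}\|F(W,w)\|$. So the error decreases by a factor $3/4$ again. The iteration converges to a pair $(W,w)\in\mathcal W\times X$ which satisfies (\ref{small}), and $F(W,w)=0$ in the sense of distributions in $\{|t|<T\}$.

Put
\begin{align*}
V_\tau=U+W-\lambda_W,\qquad\psi=e^{-\Phi(t)-\Im\kappa\cdot y}(u_0+w).
\end{align*}
Then $\lambda(V_\tau)=0$ and $\Delta\psi=V_\tau\psi$, and $\psi$ is smooth by elliptic regularity. Since $\|W\|_{C^k}\leq C\tau^k\delta_0\to0$, we have $V_\tau\to V_0-\lambda(V_0)$ in $C^k$. The upper bound in (\ref{profile}) follows from (\ref{Phi}), (\ref{u0}) and (\ref{small}).

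For the lower bound take a packet $b$ in the window $I_0$, and note that $\chi_0(0)=1$. By Lemma \ref{private}(a), no other $u_{b'}$ contains the $y$-frequency of $\xi_b$. So the Fourier coefficient of $(u_0+w)(0,\cdot)$ at this frequency is $1+o(1)$. Hence $|u_0+w|\geq1/2$ somewhere on $\{0\}\times[0,2\pi]^{d-1}$. The real or the imaginary part of $\psi$ is the required solution.
\end{proof}

We return to the equation (\ref{main}).

\begin{proof}[Proof of Theorem \ref{th1}]
Fix rational radii $r_1<r_2<r_3$ and an integer $n\geq1$. Let $\mathcal G_n$ be the set of positive $a\in C^\infty(\T^d)$ for which (\ref{fail}) holds for some $\epsilon<1/n$, some $\delta\in(0,1)$ with $\epsilon^{-1}\leq|\ln\delta|^\theta$, and some solution $u_\epsilon\in H^1(\B_{r_3})$.

This set is open. Indeed, for a nearby coefficient and the same $\epsilon$, solve the Dirichlet problem with the boundary values of $u_\epsilon$. The first inequality in (\ref{fail}) persists by the maximum principle. The other two persist because the solution depends continuously on the coefficient, uniformly on $\B_{r_2}$.

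To see that $\mathcal G_n$ is dense, fix $a$ and $k$. Write $a=c_0\rho_V^2$ with $V=\Delta\sqrt a/\sqrt a$, and approximate $V$ in $C^k$ by a real trigonometric polynomial $V_0$. Let $V_\tau$ and $\psi$ be given by Theorem \ref{th2}. Then $a_\tau=c_0\rho_{V_\tau}^2$ converges in $C^k$ to $c_0\rho_{V_0}^2$, which is as close to $a$ as we wish. It remains to check that $a_\tau\in\mathcal G_n$ for large $\tau$.

Let $R=T/(4r_3)$ and $\epsilon=1/R$. Let $x_0=(t_*,0)$, where $t_*\in2\pi\Z$ is nearest to $(r_1+r_2)R/2$. The function
\begin{align*}
u_\epsilon(x)=e^{-3r_3ER}\,\frac{\psi}{\rho_{V_\tau}}(x_0+Rx)
\end{align*}
solves (\ref{main}) with the coefficient $a_\tau$ in $\B_{2r_3}$. The functions $\rho_{V_\tau}$ are bounded above and below, uniformly in $\tau$. The ball of radius $r_1R$ about $x_0$ lies in $\{t\geq(r_2-r_1)R/4\}$, while the ball of radius $r_2R$ contains $\{0\}\times[0,2\pi]^{d-1}$. So (\ref{profile}) gives
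\begin{align*}
\|u_\epsilon\|_{r_3}<1,\qquad\|u_\epsilon\|_{r_1}<e^{-c\tau T},\qquad\|u_\epsilon\|_{r_2}\geq e^{-CET},
\end{align*}
with $c,C$ now depending also on the radii. Take $\delta=e^{-c\tau T}$. We have $ET=\tau^{3+456/d}$, whereas
\begin{align*}
|\ln\delta|^\theta=c^\theta\tau^{(4+76/d)\theta}\geq c^\theta\tau^{3+457/d}.
\end{align*}
Thus (\ref{fail}) and $\epsilon^{-1}\leq|\ln\delta|^\theta$ hold for large $\tau$.

By Baire's theorem, the intersection $\mathcal G$ of the sets $\mathcal G_n$, over all $n$ and all rational radii, is a dense $G_\delta$. For arbitrary radii we use rational ones with $r_1<r_1'<r_2'<r_2$ and $r_3'>r_3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For the solutions of Theorem \ref{th1} the inequality would give
\begin{align*}
-|\ln\delta|^\theta\leq C|\ln\delta|^{\beta\theta}-\alpha|\ln\delta|.
\end{align*}
This is impossible as $\delta\to0$, since $\theta<1$ and $\beta\theta<1$.
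\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Apply Theorem \ref{th1} with $r_1=\varrho^2<r_2<\varrho$ and $r_3=1$. The local boundedness estimate is uniform in $\epsilon$, so
\begin{align*}
\int_{\B_\varrho}u_\epsilon^2\geq c\exp(-2|\ln\delta|^\theta),\qquad\int_{\B_1}u_\epsilon^2\leq C,\qquad\int_{\B_{\varrho^2}}u_\epsilon^2\leq C\delta^2.
\end{align*}
The hypothesis in (\ref{doub}) holds with $N=C\exp(2|\ln\delta|^\theta)$. The conclusion with $r=\varrho$ forces $C(N)\geq\delta^{-1}$ for small $\delta$.
\end{proof}

We end with the upper bound, which only combines known inequalities.

\begin{proof}[Proof of Proposition \ref{upper}]
Let $[u]_r$ be the normalized $L^2$ norm on a ball of radius $r$. By \cite[Theorem 1.4]{AKS1}, there are $\varrho\in(0,\frac12]$ and $c,C>0$, depending only on $d$ and the ellipticity, such that a solution in a ball of radius $r\geq C\epsilon$ satisfies, on concentric balls,
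\begin{align*}
[u_\epsilon]_{\varrho r}\leq[u_\epsilon]_{\varrho^2r}^{1/4}[u_\epsilon]_r^{3/4}+e^{-cr/\epsilon}[u_\epsilon]_r.
\end{align*}
Next, if $|\Delta\psi|\leq K|\psi|$ in a ball of radius $4r$, with $K\geq1$, the Carleman estimate of \cite{BK} (see also \cite{K}) gives
\begin{align*}
[\psi]_{2r}\leq e^{CK^{2/3}}[\psi]_r^{\alpha}[\psi]_{4r}^{1-\alpha},
\end{align*}
with $C$ and $\alpha\in(0,1)$ depending only on $d$ and $r$. This applies to $\psi=\sqrt{a(x/\epsilon)}\,u_\epsilon$ with $K=C\epsilon^{-2}$. Iterate each inequality along chains of balls of a fixed small radius, as in \cite{KZ}, and use local boundedness. With a new $\alpha>0$ we get
\begin{align*}
\|u_\epsilon\|_{r_2}\leq C(\delta^\alpha+e^{-c/\epsilon})\qquad\mbox{and}\qquad\|u_\epsilon\|_{r_2}\leq\exp(C\epsilon^{-4/3})\,\delta^\alpha.
\end{align*}
The first bound is trivial when $\epsilon$ is not small. If $C\epsilon^{-4/3}\leq\frac\alpha2|\ln\delta|$, the second bound gives (\ref{34}). Otherwise $\epsilon^{-1}\geq c|\ln\delta|^{3/4}$, and the first one does.
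\end{proof}

\end{document}
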